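\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Random graphs triangulate surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The genus of the binomial random graph $G(n,p)$ has been known asymptotically since 1995. We find it exactly for all $p\geq n^{-1/2+\varepsilon}$: with high probability, the orientable and the non-orientable genus both equal the lower bounds given by Euler's formula. The exponent $1/2$ is optimal. This gives the sharp threshold for a spanning triangulation of any surface of genus at least $n^{3/2+\varepsilon}$. The same method proves Yuster's conjecture on triangle packings in random graphs up to a factor $n^{o(1)}$ in $p$.
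\end{abstract}

\section{Introduction}

When does the binomial random graph $\G\sim G(n,p)$ contain a spanning triangulation of a given surface? Bollob\'as and Frieze~\cite{BF} studied this question for the sphere. Vakhrushev and Zhukovskii~\cite{VZ} found the order of magnitude of the threshold for a disc with any boundary length, and asked about other surfaces and about prescribed boundaries.

Let $\Sigma$ be a closed connected surface of Euler genus $h=2-\chi(\Sigma)$. A triangulation of $\Sigma$ with $n$ vertices has
\begin{equation}\label{eq:m}
m=3n-6+3h
\end{equation}
edges. For a fixed surface these are a vanishing fraction of the edges present at the threshold. As $h$ grows, the triangulation needs more and more of the random graph, and in the extreme case it needs every edge. Whether a graph is itself a triangulation is a classical problem. For $K_n$ it is settled by the Map Colour Theorem of Ringel and Youngs~\cite{Ringel}.

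Our main result extends that theorem to random graphs. Write $g(G)$ for the genus of $G$ and $\tilde g(G)$ for its non-orientable genus. We say that an event holds \emph{wvhp} (with very high probability) if its probability is $1-n^{-\omega(1)}$.

\begin{theorem}\label{th:main}
Let $\varepsilon>0$ be fixed, $n^{-1/2+\varepsilon}\leq p\leq 1$, and $\G\sim G(n,p)$. Then wvhp
$$
g(\G)=\left\lceil\frac{e(\G)-3n+6}{6}\right\rceil
\qquad\text{and}\qquad
\tilde g(\G)=\left\lceil\frac{e(\G)-3n+6}{3}\right\rceil .
$$
\end{theorem}

Thus $\G$ triangulates a surface whenever its number of edges allows it to. The exponent cannot be improved: if $1/n\ll p\leq n^{-1/2}$, then a positive proportion of the edges lie in no triangle, and both formulae fail.

Let $p_c(\Sigma)$ be the value of $p$ at which $\G$ contains a spanning triangulation of $\Sigma$ with probability $1/2$.

\begin{theorem}\label{th:threshold}
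Let $\Sigma=\Sigma(n)$ be a closed connected surface, orientable or not, with $h\gg n$ and $m\leq\binom n2$. Then
$$
p_c(\Sigma)=n^{o(1)}\left(h^{-1/3}+\frac{h}{n^2}\right).
$$
If $h\geq n^{3/2+\varepsilon}$ for a fixed $\varepsilon>0$, then wvhp the uniformly random graph with $n$ vertices and exactly $m$ edges triangulates $\Sigma$, and $p_c(\Sigma)=(6+o(1))h/n^2$.
\end{theorem}

So the threshold first falls with the genus, reaches $n^{-1/2+o(1)}$ at $h=n^{3/2}$, and then rises. We can also prescribe a boundary of any length. For a family $\mathcal C$ of cycles put $b(\mathcal C)=\sum_{C\in\mathcal C}(|C|-3)$. A \emph{$\mathcal C$-embedding} of a graph $H$ on $[n]$ is a cellular embedding in an orientable surface in which each cycle of $\mathcal C$ bounds a face and all other faces are triangles. By Euler's formula it can exist only if
\begin{equation}\label{eq:cong}
e(H)+b(\mathcal C)\equiv 3n\pmod 6 .
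\end{equation}

\begin{theorem}\label{th:boundary}
Let $\varepsilon,p,\G$ be as in Theorem~\ref{th:main}. Let $\mathcal C=\mathcal C(n)$ be any given family of vertex-disjoint cycles on $[n]$, and let $H$ be the union of $\G$ and these cycles. Then wvhp $H$ has a $\mathcal C$-embedding provided that~\eqref{eq:cong} holds.
\end{theorem}

\paragraph{Related work.} Archdeacon and Grable~\cite{AG} and R\"odl and Thomas~\cite{RT} proved that typically $g(\G)=(1+o(1))pn^2/12$ for $p\gg n^{-1/2}$. They used almost perfect matchings in hypergraphs, so their embeddings have many non-triangular faces. Sparser graphs were treated in~\cite{RT,DKK}. To our knowledge, the exact genus was not known even for $p=1/2$. Triangulations of a prescribed $n$-gon in the plane were studied in~\cite{KZZ}.

The closest problem in design theory concerns edge-disjoint triangles. Yuster~\cite{Yuster} conjectured that they can cover all but $3n$ edges of $\G$ once $p$ exceeds a constant multiple of $\sqrt{\log n/n}$. The best result we know of is due to Delcourt, Kelly and Postle~\cite{DKP}, who proved this conclusion for $p\geq n^{-1/3+\varepsilon}$. Our lemmas cover the missing exponents.

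\begin{theorem}\label{th:packing}
Let $\varepsilon>0$ be fixed and $n^{-1/2+\varepsilon}\leq p\leq n^{-1/4}$. Then wvhp $\G$ has edge-disjoint triangles covering all but at most $3n$ edges.
\end{theorem}

\paragraph{Proof outline.} A hypergraph matching gives a system of triangular faces and one long face, the \emph{hole}. The usual way to remove such a defect is to use absorbers of bounded size, as in~\cite{BKLO,DKP}. For $p\leq n^{-1/3-\varepsilon}$ this approach meets an obstacle: short cycles of $\G$ need not bound any disc made of triangles~\cite{Babson,CFH}.

We use instead a single absorber with more than $n^{3/2}$ faces. It is a surface whose faces are coloured black and white, with the hole as one black face and all other faces triangles. The two colours cover the same edges. So if the black triangles are already among our faces, then exchanging black for white removes the hole. We take a random branched cover of a fixed surface and label its vertices randomly. The main step (Lemma~\ref{lm:absorber}) shows that its black triangles are almost as spread as independent random triangles. The theorem of Frankston, Kahn, Narayanan and Park then finds them in a random reservoir of triangles. Spreadness also drives the upper bounds in~\cite{VZ}, and it was combined with absorption in~\cite{DKP}.

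Two difficulties remain. First, the hole must be independent of the reservoir. We therefore split $\G$ into cyclically ordered parts, and absorb the hole of each part with the reservoir lying in the next. Second, the faces around every vertex must form one cycle. For this, each corner of a reservoir triangle carries a random number that fixes its position around the vertex, and the absorber specifies these numbers too.

\paragraph{Organisation.} Section~\ref{sc:pre} collects the tools and Section~\ref{sc:lower} proves the lower bounds. Sections~\ref{sc:reservoir}--\ref{sc:absorber} construct the reservoir, the approximate triangulation and the absorber. Section~\ref{sc:assembly} puts them together, and Section~\ref{sc:further} lists open problems.

\paragraph{Notation.} We may assume $\varepsilon\leq 1/10$. Put $\delta=\varepsilon/1000$ and $K=\lceil n^{3\delta}\rceil$, and fix an even integer $k\geq 10/\delta$. Implicit constants may depend on $\varepsilon$ and $k$. The letter $d$ always denotes a number with $n^{1/2+\varepsilon/2}\leq d\leq n^{4/5}$. A graph $Z$ on $[n]$ is \emph{thin} if its maximum degree $\Delta(Z)$ is at most $n^{4/5}$. We write $G_Z(p)$ for $G(n,p)$ with the edges of $Z$ removed.

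\section{Preliminaries}\label{sc:pre}

Each edge $\{x,y\}$ gives two \emph{darts} $xy$ and $yx$. A \emph{face system} in a graph is a family of directed closed walks, called faces, that uses each dart at most once. The triangle $(x,v,y)$ has darts $xv,vy,yx$. Consecutive darts $xv,vy$ of a face form a \emph{corner} $x\mapsto y$ at $v$. The corners at $v$ are the arcs of a digraph on $N(v)$, the \emph{link} of $v$, which is a disjoint union of paths and cycles. The system is \emph{acyclic} if no link contains a cycle.

If every dart is used, then gluing the faces gives a closed orientable surface, possibly disconnected, with one vertex for each cycle of each link. If the graph is connected and every link is a single cycle, then this is a cellular embedding.

A random subset $S$ of a finite set is \emph{$q$-spread} if $\Prob(T\subseteq S)\leq q^{|T|}$ for all $T$. The next statement follows from the main theorem of~\cite{FKNP} by taking $\log^2n$ independent trials.

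\begin{theorem}[\cite{FKNP}]\label{th:FKNP}
Let $S$ be a $q$-spread random subset of a finite set $X$, with $|S|\leq n^2$. Keep each element of $X$ independently with probability $\pi\geq q\log^4n$. Then wvhp the kept set contains a set from the support of $S$.
\end{theorem}

We also use a special case of a theorem of Ehard, Glock and Joos.

\begin{theorem}[\cite{EGJ}]\label{th:EGJ}
Let $\eta=1/450$ and let $\Delta$ be large. Consider a $3$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\eta^2})$ edges. Given at most $\exp(\Delta^{\eta^2})$ sets $E_v$ of its edges, each of size at least $\Delta^{3/2}$, there is a matching with $(1\pm\Delta^{-\eta})|E_v|/\Delta$ edges in every $E_v$.
\end{theorem}

Finally, we need to map graphs with many more than $n$ vertices into $K_n$ without repeating edges. Let $\Gamma$ be a simple graph whose edges are divided into \emph{old} and \emph{new}. Let $\phi$ assign labels from $[n]$ to some of its vertices. We always assume that the two ends of an old edge have labels, that these differ, and that each pair of labels occurs on at most two old edges.

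For $x\neq y$, an \emph{$xy$-wedge} is a pair of edges $\alpha\alpha'$, $\beta'\beta$, not both old, such that $\phi(\alpha)=x$, $\phi(\beta)=y$, and $\alpha',\beta'$ either coincide or have the same label.

\begin{defin}
Given $d$ and a thin graph $Z$, the labelling $\phi$ is \emph{$D$-good} if
\begin{itemize}
\item[(G1)] the new edges with both ends labelled are mapped to distinct edges of $K_n-Z$, and no unlabelled vertex has two neighbours with the same label;
\item[(G2)] for each $x$, the degrees of the vertices labelled $x$ sum to at most $Dd$;
\item[(G3)] for all $x\neq y$, there are at most $Dd^2/n$ $xy$-wedges.
\end{itemize}
\end{defin}

\begin{lemma}\label{lm:label}
For every $D$ there is $D'$ such that the following holds for large $n$. Let $\phi_0$ be $D$-good, and call the unlabelled vertices \emph{free}. Suppose that there are at most $Dnd$ free vertices, each of degree at most $D$. Then $\phi_0$ has a random $D'$-good extension to all of $\Gamma$ in which, for every $j$, any $j$ free vertices receive any prescribed labels with probability at most $(D'/n)^j$.

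If the number of free vertices is at least $nd/D$ and equals $\sum_x\mu_x$ for integers $0\leq\mu_x\leq Dd$, then we may also require that exactly $\mu_x$ of them receive the label $x$.
\end{lemma}

The proof is a switching argument, given in Appendix~\ref{app}.

\section{Lower bounds}\label{sc:lower}

A simple graph embedded in a surface of Euler genus $h$ has at most $3n-6+3h$ edges. This gives the lower bounds in Theorem~\ref{th:main}.

By~\eqref{eq:m}, we have $p_c(\Sigma)\geq(1-o(1))m/\binom n2$. Next, a triangulation with $m$ edges has $f=2m/3$ faces. There are at most $2^m(2m)^m$ ways to glue $f$ numbered triangles, and $n!$ ways to name the vertices. Each triangulation arises at least $f!$ times. Hence the expected number of spanning triangulations of $\Sigma$ in $\G$ is at most $n!\cdot O(m^{1/3}p)^m$. For $h\gg n$ we have $(n!)^{1/m}=n^{o(1)}$, so $p_c(\Sigma)\geq n^{-o(1)}h^{-1/3}$.

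\section{Upper bound: the reservoir}\label{sc:reservoir}

A \emph{token} is a directed triangle of $K_n$ with a number from $[n]$, called a \emph{slot}, attached to each of its corners. Each triple of vertices carries $2n^3$ tokens.

Given $p$ and a graph $A$, define the \emph{reservoir} $W_p(A)$ as follows. Let $\lambda=1/(200np^2)$, and make each token \emph{active} independently with probability $\lambda/(2n^3)$. Scan the tokens in a fixed order. Accept a token if it is active, its edges lie in $A$, and it shares no edge with a token accepted earlier.

\begin{lemma}\label{lm:reservoir}
Let $n^{-1/2+\varepsilon/2}\leq p\leq n^{-1/4}$, let $Z$ be thin, and let $A\sim G_Z(p')$ with $p\leq p'\leq 2p$. Let $S$ be a random set of edge-disjoint tokens that avoids $Z$ and is $(n^{-\delta/3}p/n^4)$-spread. Then wvhp $W_p(A)$ contains a set from the support of $S$.
\end{lemma}

Taking for $S$ one uniformly random token at $v$ that avoids $Z$, we see that wvhp the reservoir covers every vertex. The first half of the proof follows Riordan's coupling~\cite{Riordan}. The second adapts a comparison argument of McDiarmid~\cite{McD}.

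\begin{proof}
We consider only tokens that avoid $Z$. Let $E_t$ be the event that $t$ is active and lies in $A$, and put $\pi=\Prob(E_t)=\lambda p'^3/(2n^3)$. Suppose that the scan has reached $t$, and that $t$ shares no edge with an accepted token. The history fixes the accepted edges to be present and excludes some of the increasing events $E_{t'}$. By Harris's inequality, $t$ is accepted with conditional probability at most $\pi$.

As in the proof of Janson's inequality~\cite[Ch.~8]{AS}, this probability is at least $\pi(1-\sum_{t'}\Prob(E_{t'}\mid E_t))$. The sum is over the excluded $t'$ that share an edge with $t$, and is computed with the accepted edges present. Wvhp the accepted edges have degrees at most $2np'$ and codegrees at most $2np'^2$, because $A$ does. As long as these bounds hold, the sum is at most
$$
3\lambda(np'^2+4np'\cdot p'+2np'^2)+\lambda<1/2 .
$$

Now drive the scan by independent uniform variables $U_t\in[0,1]$, accepting $t$ when $U_t$ is below its conditional probability. Let $X=\{t:U_t\leq\pi\}$, and call $t\in X$ \emph{marked} if $U_t\leq\pi/2$. The reservoir lies in $X$. Wvhp it contains every marked token that shares no edge with another token of $X$.

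Toss a fair coin for each pair consisting of a token and one of its edges. For a set $E$ of edges, say that $t\in X$ \emph{passes} at its edge $e$ if either $e\in E$ and no other token of $X$ contains $e$, or $e\notin E$ and the coin of $(t,e)$ shows heads. Call $t$ \emph{alive} if it is marked and passes at all three edges. Call a set of tokens \emph{successful} if it contains a set from the support of $S$, and let $P(E)$ be the probability that the alive tokens are successful.

For $E=\emptyset$, tokens are alive independently with probability $\pi/16=\Omega(p/n^4)$. So $P(\emptyset)=1-n^{-\omega(1)}$ by Theorem~\ref{th:FKNP}. It remains to show that $P(E+e)\geq P(E)$ for $e\notin E$.

Condition on the tokens of $X$ that avoid $e$ and on the coins of all other edges. Let $Y$ be the set of tokens of $X$ that contain $e$. Let $P_0$ be the probability that the alive tokens avoiding $e$ are successful; it is the same for $E$ and $E+e$. For $t\in Y$, let $u(t,Y)$ be the probability, over the marks, of the following event: the alive tokens avoiding $e$ are unsuccessful, they become successful when $t$ is added, and $t$ is marked and passes at its other two edges. A set in the support has at most one token containing $e$. Hence, conditionally,
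$$
P(E)\leq P_0+\frac12\,\mathbb E\sum_{t\in Y}u(t,Y),\qquad
P(E+e)=P_0+\sum_t\Prob(Y=\{t\})\,u(t,\{t\}).
$$
When $Y$ is replaced by $\{t\}$, at most $2(|Y|-1)$ further tokens avoiding $e$ pass at all their edges. The event defining $u(t,Y)$ does not depend on their marks. If it holds and they are all unmarked, then the event defining $u(t,\{t\})$ holds. So $u(t,Y)\leq4^{|Y|-1}u(t,\{t\})$.

Finally, $\mathbb E|Y|=O(p)=o(1)$ gives $\sum_{Y_0\ni t}\Prob(Y=Y_0)4^{|Y_0|-1}\leq2\Prob(Y=\{t\})$. Therefore $P(E)\leq P(E+e)$.
\end{proof}

\section{Upper bound: an approximate triangulation}\label{sc:approx}

We first arrange the corners of the reservoir around each vertex in the order of their slots, breaking ties arbitrarily.

\begin{lemma}\label{lm:fans}
Let $W$ be a set of edge-disjoint tokens such that each vertex lies in at least one and at most $d$ of them. Let $Z\supseteq E(W)$ be thin, and let $B\sim G_Z(p)$ with $p\geq n^{\delta}d/n$. Then wvhp $W$ extends to an acyclic system of triangles in $E(W)\cup B$ in which, at every vertex, all corners of $W$ lie on one path of the link in the order of their slots.
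\end{lemma}

\begin{proof}
We build a graph $\Gamma$. Start with the vertices $[n]$, labelled by themselves, and the old edges $E(W)$. For each dart $xy$ of $W$, add a free vertex $z$, its \emph{ear}, and the triangle $(y,x,z)$.

Let $x\mapsto y$ and $x'\mapsto y'$ be corners of $W$ at $v$ that are consecutive in the linear order of slots. Let $w_0$ and $w_{k+1}$ be the ears of $vy$ and $x'v$. Add free vertices $w_1,\ldots,w_k$ and the \emph{fan} of triangles $(w_j,v,w_{j+1})$, $0\leq j\leq k$.

Every link in $\Gamma$ is now a path, and at $v$ this path has the required order. Let $\phi$ be given by Lemma~\ref{lm:label}, and let $I$ be the image of the new edges. By (G1), the images of the triangles form an acyclic system. By Theorem~\ref{th:FKNP}, it suffices to show that $I$ is $O(n^{1/k}d/n)$-spread.

Fix a set $T$ of $t$ edges. At a cost of $O(1)^t$, guess the position of the preimage of each edge within its ear triangle or fan, and which end is which. Choose $j_0$ such that at most $t/k$ edges have position $w_{j_0}w_{j_0+1}$, and discard these edges.

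The \emph{parents} of an ear are the ends of its dart. The parents of $w_j$, $1\leq j\leq k$, are $v,w_{j-1}$ if $j\leq j_0$, and $v,w_{j+1}$ otherwise. The two parents of a vertex are adjacent, and each remaining edge of $T$ must come from an edge joining a child to a parent. Order the positions so that parents precede children.

We choose the preimages of the edges of $T$ in the order of their children, and give weight $O(1/n)$ to each newly labelled vertex. By Lemma~\ref{lm:label}, the total weight bounds $\Prob(T\subseteq I)$. We need only keep partial labellings that extend to a good labelling with $T\subseteq I$. Let $xz$ be the next edge, where $z$ is the label of the child. The child is not yet labelled, and there are two cases.

Suppose that its other parent edge is not mapped to a remaining edge of $T$. By (G2), there are $O(d)$ choices for the preimage of $xz$ in which the parent is already labelled. The other $O(nd)$ choices have an extra weight $O(1/n)$. Including the weight of the child, the total is $O(d/n)$.

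Otherwise we place two edges $xz,yz$ at once. We choose $y$ and the edge between the parents, which leaves $O(1)$ choices for the child. If both parents are already labelled, then this edge and the preimage of $yz$ form an $xz$-wedge in any good extension with $T\subseteq I$. So there are $O(d^2/n)$ choices. If not, then there are $O(d)$ choices for $y$, and for each of them the choices of the edge have total weight $O(d/n)$. Including the child, the total is $O(d^2/n^2)$.

Each edge thus contributes $O(d/n)$, and $\Prob(T\subseteq I)\leq O(1)^t(d/n)^{t-t/k}$.
\end{proof}

Next we cover almost all remaining darts.

\begin{lemma}\label{lm:nibble}
Let $n^{-1/2+\varepsilon}/3\leq p\leq n^{-1/4}$. Let $Z$ be thin with codegrees at most $np/K$, and let $R\sim G_Z(p)$. Let $\mathcal P$ be an acyclic face system in a graph $J\subseteq Z$ with $\Delta(J)\leq np/10$. Then wvhp we can add triangles to $\mathcal P$ to get an acyclic system in $J\cup R$ whose unused darts form a connected spanning digraph with $\Omega(n^2p/K)$ darts and degrees $O(np/K)$.
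\end{lemma}

\begin{proof}
Let $a_xnp$ be the number of unused darts of $J$ leaving $x$; the same number enter $x$. Let $\bar a$ be the average of the $a_x$. For all $v\neq x$ choose a uniform height $\hgt_v(x)\in[K]$. Heights are equal along each path of the link of $v$ in $\mathcal P$, and are otherwise independent.

A \emph{candidate} is a triangle of unused darts of $J\cup R$, at most one of them in $J$, such that $\hgt_v(y)=\hgt_v(x)+1$ for each of its corners $x\mapsto y$ at $v$. Keep a candidate with probability $1/2$ if it has a dart in $J$. Keep any other candidate $(x,y,z)$ with probability $(1-a_x-a_y-a_z+\bar a)/2$. The kept candidates form a $3$-uniform hypergraph on the unused darts, with codegrees at most $1$.

Call a dart $xy$ \emph{extreme} if $\hgt_y(x)=K$ or $\hgt_x(y)=1$. Extreme darts have degree $0$. Put $\Delta=np^2/(2K^3)$. Given its two heights, a non-extreme dart of $J$ has expected degree $(1+O(1/K))\Delta$. For a non-extreme dart $xy$ of $R$, we use $\sum_z(a_z-\bar a)=0$ to get the expected degree
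$$
\frac{1+O(1/K)}{2K^3}\Big(np^2(1-a_x-a_y)+(a_x+a_y)np\cdot p\Big)=(1+O(1/K))\Delta .
$$
Different third vertices contribute independently. So, by Chernoff's bound, wvhp all these degrees are $(1+O(1/K))\Delta$. Also wvhp $\Theta(np)$ unused darts leave each vertex, and $O(np/K)$ of them are extreme.

Apply Theorem~\ref{th:EGJ}, with $E_v$ the set of kept candidates containing $v$. Since $\Delta^{1/450}\geq K$, the matching uses all but $O(np/K)$ darts at each vertex. New corners increase the height and old corners preserve it, so the system stays acyclic. Finally, the darts $xy$ of $R$ with $\hgt_y(x)=K$ stay unused. Wvhp there are $\Omega(n^2p/K)$ of them and they form a connected spanning digraph.
\end{proof}

\section{Upper bound: a spread absorber}\label{sc:absorber}

Let $L$ be a closed walk in $K_n$ that repeats no dart. A \emph{scheme} at $v$ is a disjoint union of directed cycles with the following arcs distinguished. There is one arc for each corner of $L$ at $v$. There are $n$ further arcs, the slots $1,\ldots,n$, which all lie on one cycle, the \emph{main} cycle. Every other cycle must contain a corner of $L$. We write $\kappa_v$ for the number of cycles.

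\begin{defin}\label{def:absorb}
Let $S$ be a set of tokens, edge-disjoint from each other and from $L$, whose corners at each vertex have distinct slots. Identify these corners with their slots in the schemes. We say that $S$ \emph{absorbs} $L$ if the darts of $L$ and $S$ can be partitioned into new triangles so that the following operation turns every scheme into a single cycle. Delete the corners of $L$ and $S$. Then, for each new corner $x\mapsto y$, join the tail of the deleted corner that starts at $x$ to the head of the deleted corner that ends at $y$.
\end{defin}

\begin{lemma}\label{lm:absorber}
Let $L$ lie in a thin graph $Z$, visit each vertex $O(d)$ times, and have length $3N$, where $N=\Omega(nd)$ is odd. Suppose that $\sum_v(\kappa_v-1)$ is even. Then there is an $O(n^{5/k}d/n^5)$-spread random set of tokens that avoids $Z$ and absorbs $L$.
\end{lemma}

The rest of this section proves the lemma.

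\paragraph{Construction of the base surface.} Take the vertices $(j,x)\in\mathbb Z_{2k}\times\mathbb Z_k$, call $j$ the \emph{layer}, and join all pairs of vertices in consecutive layers. For $z=(z_0,z_1)\in\mathbb Z_k^2$, consider the $2k$-cycles
$$
P_z=\big((j,\,z_{j\bmod 2})\big)_{j},\qquad P'_z=\big((j,\,z_{j\bmod 2}+\lfloor j/2\rfloor)\big)_{j}.
$$
Every edge lies on one cycle of each family. Cone off each of these cycles with a new \emph{apex}.

At $(j,x)$, the first family joins $(j-1,y)$ to $(j+1,y)$ and the second joins it to $(j+1,y+1)$. So the faces at $(j,x)$ form one cycle, and we get a triangulated closed surface $\Theta_0$ with $V=4k^2$ vertices. Directing the two families oppositely orients it.

Colour the triangle of $P_z$ on the layers $j,j+1$ black if $j$ is even, and that of $P'_z$ black if $j$ is odd. Colour the other faces white. Each edge has one face of each colour. Each vertex has $k$ or $2k$ black corners, which is an even number. Every $3$-cycle contains an apex and is therefore a face.

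Let $F_0$ be the black triangle of $P_{(0,0)}$ on the layers $0,1$. For $1\leq i<k$, let $X_i$ consist of the layers $2i,2i+1$ and the apexes of the cycles $P_z$ with $z_1-z_0=i$. These sets are disjoint from each other and from $F_0$. Each $X_i$ is connected, contains $K_{k,k}$, and contains a neighbour of every vertex.

Let $Y_i$ consist of the edges inside $X_i$ and one edge from every other vertex to $X_i$. Then $Y_i$ is a connected spanning subgraph of genus at least $2$, and its vertices of degree $1$ are exactly those outside $X_i$.

\paragraph{Construction of the random cover.} Take $N$ copies of every face other than $F_0$, and one black $3N$-gon, the \emph{hole}. Regard the sides of the hole, in turn, as copies of the three sides of $F_0$. Each edge $e$ of $\Theta_0$ now has $N$ black and $N$ white sides above it. Glue them in pairs by a permutation $\sigma_e\in S_N$.

Walking once around a vertex of $\Theta_0$ gives a product of permutations $\sigma_e^{\pm1}$, with an $N$-cycle $c$ inserted at one corner of $F_0$. Choose $(\sigma_e)$ uniformly, subject to all $V$ products being the identity. The result is an oriented surface $\Theta$ whose graph is an $N$-fold cover of the graph of $\Theta_0$, and so is simple. Its vertices above $F_0$ are the $3N$ distinct vertices of the hole.

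The next claim uses the classical Frobenius--Mednykh method of counting covers; see~\cite{LS,MP}.

\begin{claim}\label{cl:cover}
Such $(\sigma_e)$ exist. For every $i$ and $s$, any $s$ prescribed gluings above edges outside $Y_i$ all occur with probability at most $2(\mathrm e/N)^s$.
\end{claim}

\begin{proof}
Let $Y$ be a connected spanning subgraph of $\Theta_0$. Fix $\sigma_e$ for $e\notin Y$, and choose the others independently and uniformly. Write the indicator that a product $w$ is the identity as $\frac1{N!}\sum_\chi\chi(1)\chi(w)$, summed over the irreducible characters of $S_N$.

Each $\sigma_e$ occurs at one end of $e$, and its inverse occurs at the other. By Schur orthogonality, averaging over $\sigma_e$ forces equal characters at the two ends, gives a factor $1/\chi(1)$, and joins the traces along the two sides of $e$. So all $V$ products are trivial with probability
\begin{equation}\label{eq:char}
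(N!)^{-V}\sum_\chi\chi(1)^{V-e(Y)}\prod_F\chi(w_F).
\end{equation}
Here $F$ runs over the boundary components of a regular neighbourhood of $Y$, and $w_F$ is the product of the fixed permutations met along $F$.

We have $\sum_\chi\chi(1)^{-2}=2+o(1)$ by~\cite{LS}. For $Y=Y_i$, the genus is at least $2$ and $|\chi(w_F)|\leq\chi(1)$, so~\eqref{eq:char} is at most $(2+o(1))(N!)^{-V}$. If $Y$ is the whole graph, then one $w_F$ is $c^{\pm1}$ and the others are trivial. As $N$ is odd, $c$ is even, so~\eqref{eq:char} equals $(2+o(1))(N!)^{-V}$.

Thus $(\sigma_e)_{e\notin Y_i}$ has density at most $2$ with respect to independent uniform permutations. A uniform permutation takes $j$ prescribed values with probability at most $(\mathrm e/N)^j$, and the claim follows.
\end{proof}

\paragraph{Construction of the triangles.} Label the vertices of the hole along $L$, and call its edges old. This labelling of $\Theta$ is $O(1)$-good. Indeed, all $3$-cycles of $\Theta_0$ are faces, so a free vertex with two labelled neighbours is the third vertex of the white face on an old edge.

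Let $\rho_v$ be the number of visits of $L$ to $v$. Choose integers $\mu_v=O(d)$ with
\begin{equation}\label{eq:mu}
\mu_v\geq\rho_v,\qquad \mu_v+\rho_v\equiv\kappa_v-1\pmod2,\qquad\sum_v(\mu_v+\rho_v)=4k^2N .
\end{equation}
This is possible because $\sum_v(\kappa_v-1)$ is even. Given $\Theta$, let $\phi$ be the labelling from Lemma~\ref{lm:label} with these multiplicities.

Direct every edge of $\Theta$ along the boundary of its black face. Then the white faces are directed triangles too. Let $S_0$ be the set of images of the black triangles. They are edge-disjoint and avoid $Z$. The images of the white triangles partition the darts of $L$ and $S_0$.

\paragraph{Checking the spread condition.}

\begin{claim}\label{cl:spread}
The set $S_0$ is $O(n^{5/k}d/n^2)$-spread.
\end{claim}

\begin{proof}
Fix a set $T$ of $t$ directed triangles. At a cost of $O(1)^t$, guess for each of them the face of $\Theta_0$ below its preimage, and which corner is which. For some $i$, at most $3t/(k-1)$ of the guessed faces meet $X_i$. Discard these triangles and call the remaining set $T'$.

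Suppose that $T\subseteq S_0$ and that the guesses are right, and identify $T'$ with its preimage. Take the hole and all triangles of $\Theta$ that share a vertex with $T'$. Glue them as in $\Theta$, but only above edges outside $Y_i$. Call the result the \emph{picture}. It records which copies of faces are used, how they are glued, and where $T'$ lies.

Let the picture have $f\leq12kt$ triangles and $s$ gluings. Its vertices are classes of corners. Every vertex of $\Theta_0$ meets $Y_i$, so the identifications of corners form no cycle. Hence exactly $3f-2s$ vertices of the picture are off the hole.

A vertex of $\Theta$ may split into several vertices of the picture. A vertex of $T'$ does not split, since all its faces are present and only one of its edges is cut. Let $a$ be the number of vertices of $T'$ off the hole. By Claim~\ref{cl:cover} and Lemma~\ref{lm:label}, a given picture arises with probability at most
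\begin{equation}\label{eq:picture}
O(1)^tN^{-s}n^{-a}.
\end{equation}

To count pictures we give their other vertices artificial labels. In a picture that can arise, label only the vertices of $T'$ and of the hole. Each edge of $\Theta$ gives at most two edges of the picture. If it gives two, then they have different, unlabelled ends above $X_i$. So the graph of the picture is simple, and its labelling is $O(1)$-good because $\phi$ is.

By the probability bound in Lemma~\ref{lm:label}, this labelling has at least $(n/O(1))^{3f-2s-a}$ extensions that are $O(1)$-good. Call these \emph{labelled pictures}. Up to a factor $O(1)^t$, the sum of~\eqref{eq:picture} over all pictures is at most the sum over all labelled pictures of
\begin{equation}\label{eq:weight}
N^{-s}n^{-(3f-2s)}=(n^{-3})^f\,(n^2/N)^s .
\end{equation}

We build a labelled picture one triangle at a time. Start with the triangles of $T'$, which are black and so are not glued to each other or to the hole. Each has $N$ possible copies and contributes $N/n^3=O(d/n^2)$ to the sum.

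Keep a list of the sides of the placed triangles, and of the sides of the hole next to an already glued side of the hole. New sides go to the end of the list. At each step, take the first listed side that is glued to an unplaced triangle, and place that triangle. Every triangle is reached, by walking around a vertex of $T'$. The chosen sides form a subsequence of a list of length at most $5f$, so specifying them costs $O(1)^t$.

The chosen side determines the face of $\Theta_0$ below the new triangle and two of its labels, say $x$ and $y$. There are $N$ possible copies. Suppose that $j$ of its sides are glued to earlier triangles or to the hole. By~\eqref{eq:weight}, each choice of the remaining data contributes $Nn^{-3}(n^2/N)^j$. Recall that $N=\Theta(nd)$.
\begin{itemize}
\item If $j=1$, the contribution is $1/n$, and there are $n$ choices for the third label.
\item If $j=2$, the contribution is $O(1/d)$. The second partner side has an end labelled $x$ or $y$, so (G2) leaves $O(d)$ choices for it.
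\item If $j=3$, the contribution is $O(n/d^2)$. A triangle has at most one side on the hole, so the other two partner sides form an $xy$-wedge. By (G3) there are $O(d^2/n)$ choices.
\end{itemize}
Each step therefore contributes $O(1)$ in total. Since $n^2/d\leq n^{3/2}$, we conclude that
$$
\Prob(T\subseteq S_0)\leq O(1)^t(d/n^2)^{t-3t/(k-1)}\leq O(n^{5/k}d/n^2)^t .\qedhere
$$
\end{proof}

\paragraph{Choosing the slots.} Fix $\Theta$, $\phi$ and $v$. A vertex of $\Theta$ labelled $v$ has black corners $\gamma_0,\ldots,\gamma_{a-1}$ in cyclic order, with $a$ even. Exchanging black for white at this vertex joins the tail of $\gamma_j$ to the head of $\gamma_{j+1}$. Let segment $j$ be the part of the scheme from $\gamma_j$ to the next of these corners. We use two moves.
\begin{itemize}
\item[(i)] Suppose that $\gamma_1,\ldots,\gamma_{a-1}$ lie on one cycle in this order, and $\gamma_0$ lies on another. After the exchange the segments follow each other in the order $0,1,3,\ldots,a-1,2,4,\ldots,a-2$. So the two cycles merge.
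\item[(ii)] Suppose that $\gamma_0,\ldots,\gamma_{a-1}$ lie on one cycle in this order. The exchange splits it in two, and a second vertex placed as in (i) merges the halves. So, for any two vertices, some cyclic order of their corners turns one cycle into one cycle.
\end{itemize}

On each of the $\kappa_v-1$ cycles other than the main one, pick a corner of $L$, and let its vertex of $\Theta$ form a group by itself. By~\eqref{eq:mu}, the other vertices labelled $v$ can be grouped in pairs, each with at most one vertex of the hole.

Treat the groups in turn. Give the corners of the group, other than a corner of $L$, distinct uniformly random unused slots. Condition on the order required by (i) for a single vertex, or by (ii) for a pair, and perform the exchange. All unused slots stay on the main cycle, and a group has at most one corner in a fixed position. So each condition has probability at least $1/(4k)!$. At the end the scheme is a single cycle.

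Doing this independently for all $v$ turns $S_0$ into a set $S$ of tokens that absorbs $L$. Only $O(d)=o(n)$ slots are used at each vertex. Hence, given $\Theta$ and $\phi$, any $j$ corners receive prescribed slots with probability $O(1/n)^j$. Together with Claim~\ref{cl:spread}, this proves Lemma~\ref{lm:absorber}.\qed

\section{Upper bound: completing the proofs}\label{sc:assembly}

\begin{lemma}\label{lm:assembly}
Let $p\geq n^{-1/2+\varepsilon}$. Let $Z'\subseteq Z$ be graphs on $[n]$ with $\Delta(Z)\leq\sqrt n\log^2n$ and $e(Z')\geq2n$, and let $\mathcal C$ be a family of vertex-disjoint cycles in $Z'$. Then wvhp $H=G_Z(p)\cup Z'$ has a $\mathcal C$-embedding provided that~\eqref{eq:cong} holds.
\end{lemma}

\begin{proof}
Let $r=\max\{2,\lceil pn^{1/2-\varepsilon}\rceil\}$. Define $p_0$ by $p_0(1+n^{-\delta}+n^{-2\delta})=p/r$, so that $n^{-1/2+\varepsilon}/3\leq p_0\leq n^{-1/2+\varepsilon}$. Put $p_A=p_0n^{-2\delta}$ and $d=np_0/K$.

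Split the edges of $G_Z(p)$ at random into graphs $A_i,B_i,R_i$, $i\in\mathbb Z_r$, of densities $p_A$, $p_0n^{-\delta}$ and $p_0$. Given at most three of them, any other is binomial on the remaining pairs, with its density multiplied by $1+o(1)$. Wvhp the union of $Z$ and any three of them is thin and has codegrees $o(d)$. Let $W_i=W_{p_A}(A_i)$.

List the edges of $Z'-E(\mathcal C)$; there are at least $n$ of them. Cut the list into consecutive intervals $Z_1,\ldots,Z_{r-1},Z_0$, and set
$$
H_i=A_{i-1}\cup B_i\cup R_i\cup Z_i ,
$$
adding $E(\mathcal C)$ to $H_0$. For $i\neq0$, we choose $|Z_i|\leq5$ so that $e(H_i)\equiv0\pmod6$. Then~\eqref{eq:cong} gives $e(H_0)+b(\mathcal C)\equiv3n\pmod6$.

\emph{The holes.} Apply Lemma~\ref{lm:fans} to $W_{i-1}$ and $B_i$, with $np_A$ in place of $d$. At each vertex $v$ we get a link path $Q_{i-1}(v)$ that contains the corners of $W_{i-1}$ in order. If $i=0$, add the cycles of $\mathcal C$ as faces. Then apply Lemma~\ref{lm:nibble} with $R=R_i$ and $J=H_i-R_i-Z_i$.

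The unused darts of $H_i$ form a connected digraph with equal in- and out-degrees, which are $O(d)$. Their number is $\Omega(nd)$ and is divisible by $3$. If it is even, remove one of the triangles added by Lemma~\ref{lm:nibble}. Let $L_i$ be an Euler tour of the unused darts. Its length is $3N_i$ with $N_i$ odd.

With $L_i$ as one more face, every dart of $H_i$ is used. Let $c_i(v)$ be the number of cycles in the link of $v$; each of them contains a corner of $L_i$. A closed orientable surface has even Euler characteristic. As $N_i$ is odd, we may count $L_i$ as $N_i$ triangles when computing this parity. We get
\begin{equation}\label{eq:parity}
\sum_vc_i(v)\equiv\frac{e(H_i)}3\equiv0\quad(i\neq0),\qquad
\sum_vc_0(v)\equiv\frac{e(H_0)+b(\mathcal C)}3\equiv n\pmod2 .
\end{equation}

\emph{The absorbers.} For $i\neq0$, let the scheme at $v$ be the link of $v$ in $H_i$ together with a new cycle that carries the slots in order. For $i=0$, let it be the link of $v$ in $H_0$ with $Q_{r-1}(v)$ replaced by a path that carries the slots in order. By~\eqref{eq:parity}, $\sum_v(\kappa_v-1)$ is even in both cases.

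Apply Lemma~\ref{lm:absorber} with the thin graph $Z\cup H_i$. It gives a random absorber with spread
$$
O(n^{5/k}d/n^5)\leq n^{-\delta/3}p_A/n^4 .
$$
For a fixed interval $Z_i$, the walk $L_i$ and the schemes depend only on $A_{i-1},W_{i-1},B_i,R_i$ and independent auxiliary choices. Condition on these, and apply Lemma~\ref{lm:reservoir} to $A_i$. Take a union bound over $i$ and over the at most $n^4$ intervals of suitable length modulo $6$. Wvhp every $W_i$ contains a set $S_i$ that absorbs $L_i$.

\emph{The links.} The triangles of $S_i$ are faces in $H_{i+1}$. For every $i$, replace $L_i$ and $S_i$ by the new triangles from Definition~\ref{def:absorb}. Every dart of $H$ is still used once, and all faces outside $\mathcal C$ are triangles.

Fix $v$, and let $Q_i(v)$ run from $s_i$ to $t_i$. Let \emph{zone $i$} consist of the corners of $Q_i(v)$ and the corners of $H_i$ at $v$ outside $Q_{i-1}(v)$. The zones partition the link, and the $i$-th replacement changes only zone $i$.

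Up to subdivision of untouched arcs, the scheme for $i\neq0$ is zone $i$ with the arcs $s_{i-1}\mapsto t_{i-1}$ and $t_i\mapsto s_i$ added. It becomes a single cycle, so the zone becomes two paths, $t_{i-1}\to t_i$ and $s_i\to s_{i-1}$. For $i=0$ the added arcs are $s_{r-1}\mapsto s_0$ and $t_0\mapsto t_{r-1}$, so the zone becomes the paths $s_0\to t_0$ and $t_{r-1}\to s_{r-1}$. The final link is therefore the single cycle
$$
s_0\to t_0\to t_1\to\dots\to t_{r-1}\to s_{r-1}\to\dots\to s_1\to s_0 .
$$
As $H$ is connected, we have a $\mathcal C$-embedding.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:boundary}]
Write $\G$ as the union of independent graphs $G_*\sim G(n,n^{-1/2}\log n)$ and $G(n,p')$, where $p'\geq n^{-1/2+\varepsilon/2}$. Expose $G_*$ first, and use Lemma~\ref{lm:assembly} with $\varepsilon/2$ in place of $\varepsilon$. The choice $Z=Z'=G_*\cup E(\mathcal C)$ gives Theorem~\ref{th:boundary}.

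By Janson's inequality, wvhp $G_*$ contains two copies of $K_5$ and cycles of all lengths $3,\ldots,8$, all vertex-disjoint. Fix them and put $Z=G_*$. Below we choose $(Z',\mathcal C)$ from a bounded list, so wvhp the lemma applies to all the choices at once.

Choose $0\leq j\leq5$ with $e(\G)+j\equiv3n\pmod6$. Take $Z'=Z$, and let $\mathcal C$ consist of the cycle of length $j+3$. The embedding has genus $(e(\G)+j-3n+6)/6$, as required.

For the non-orientable genus, choose $0\leq j\leq2$ with $3\mid e(\G)+j$, and again put the cycle of length $j+3$ in $\mathcal C$. On the vertex set $\mathbb Z_5$, the triangles $\{x,x+1,x+2\}$ form a M\"obius band with graph $K_5$. It has five inner edges, and its boundary is a pentagon. Removing the inner edges from $Z'$ and adding the pentagon to $\mathcal C$ lowers $e(H)+b(\mathcal C)$ by $3$.

Do this for one or both copies of $K_5$, so that~\eqref{eq:cong} holds. In the resulting embedding, replace these pentagonal faces by their bands. This embeds $\G$ in a non-orientable surface with one face of length $j+3$ and all other faces triangles. Its Euler genus is $(e(\G)+j-3n+6)/3$.
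\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
Let $h\geq n^{3/2+\varepsilon}$ and $p=m/\binom n2$. Since $\Prob(e(\G)=m)\geq n^{-2}$, Theorem~\ref{th:main} also holds for the uniform graph with $m$ edges. By~\eqref{eq:m}, its embedding in $\Sigma$ is a triangulation. With Section~\ref{sc:lower}, this gives $p_c(\Sigma)=(1+o(1))m/\binom n2$.

Now let $n\leq h\leq n^{3/2+\varepsilon}$. Put $n'=\lfloor h^{1/(3/2+\varepsilon)}\rfloor\leq n$ and $p=7h/n'^2=\Theta(n'^{-1/2+\varepsilon})$. By the first part, wvhp $\G$ contains a triangulation of $\Sigma$ on $[n']$. It has at least $2h$ faces and degrees $O(n'p)$.

Insert the other vertices one at a time, each into an unused original face to whose three vertices it is adjacent. At least $h$ faces are always unused. By Janson's inequality, a step fails with probability $\exp(-\Omega(\min\{hp^3,h/n'\}))=n^{-\omega(1)}$. Hence $p_c(\Sigma)\leq p\leq h^{-1/3+\varepsilon}$. As $\varepsilon$ is arbitrary, the upper bound follows.
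\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:packing}]
Split $\G$ into $A_i,B_i,R_i$, $i\in\mathbb Z_2$, of densities $p_A=p_0n^{-2\delta}$, $p_0/K$ and $p_0=(1/2+o(1))p$. Put $d=np_0/K$ and $W_i=W_{p_A}(A_i)$.

Run the proof of Lemma~\ref{lm:nibble} for $J=A_{i-1}-E(W_{i-1})$ and $R=R_i$, with edges in place of darts and without heights. Every edge then has degree $(1+O(1/K))np_0^2/2$ in the hypergraph. So we get edge-disjoint triangles in $J\cup R$ that leave a graph with degrees $O(d)$. Add $B_i$ to this graph.

Wvhp $B_i$ has $\Omega(nd)$ edges, has degrees $O(d)$, and contains two spanning trees and cycles of lengths $3,\ldots,8$, all edge-disjoint. Discard a subforest of the first tree to make all degrees even. Then discard one of the cycles to make the number of edges $3$ modulo $6$. The second tree keeps the graph connected, so it has an Euler tour $L_i$.

Apply Lemma~\ref{lm:absorber} with each scheme a single cycle, and then Lemma~\ref{lm:reservoir} as before. Wvhp there is $S_i\subseteq W_i$ such that the edges of $L_i$ and $S_i$ split into triangles. Use these, the triangles of $W_i\setminus S_i$, and the triangles found above. Only the at most $2(n+7)$ discarded edges stay uncovered.
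\end{proof}

\section{Further questions}\label{sc:further}

Our proof needs the factor $n^\varepsilon$, because the estimate in Claim~\ref{cl:spread} loses $n^{5/k}$ and a constant that grows with $k$. We expect the formulae of Theorem~\ref{th:main} to hold with probability tending to $1$ once $p\geq C\sqrt{\log n/n}$ for a large constant $C$. Is the only obstacle an edge that lies in fewer than two triangles?

For $n\ll h\leq n^{3/2}$, Theorem~\ref{th:threshold} gives only the exponent of the threshold, and it does not cover $h=O(n)$. Is $p_c(\Sigma)=\Theta((n+h)^{-1/3})$ for all $h\leq n^{3/2}$? Finally, Theorem~\ref{th:FKNP} gives no efficient way to find the absorbers. Can a minimum genus embedding of $\G$ be found in polynomial time when $p=n^{-1/2+\varepsilon}$?

\appendix
\section{Proof of Lemma~\ref{lm:label}}\label{app}

By adding isolated free vertices, we may assume that there are $M=\Theta(nd)$ free vertices and that the $\mu_x$ are given. Call a partial extension of $\phi_0$ \emph{proper} if it satisfies (G1) and gives each label $x$ to at most $\mu_x$ free vertices. Such a labelling satisfies (G2) with a larger constant.

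Say that $x$ is \emph{blocked} at a free vertex $\alpha$ in either of two cases:
\begin{itemize}
\item a neighbour of $\alpha$ has a label that equals $x$, or is adjacent to $x$ in $Z$ or in the image of $\Gamma$;
\item a free neighbour of $\alpha$ has a neighbour labelled $x$.
\end{itemize}
Giving $\alpha$ an unblocked label preserves (G1). At each free vertex $O(n^{4/5})$ labels are blocked, and each label is blocked at $O(n^{4/5}d)$ vertices.

\paragraph{Existence.} Let $x$ be a label used fewer than $\mu_x$ times. If at least $M/2$ vertices are unlabelled, give $x$ to one at which it is not blocked. Otherwise take any unlabelled $\alpha$. Choose a labelled free vertex $\beta$ such that $x$ is not blocked at $\beta$, and the label $y$ of $\beta$ differs from $x$ and is not blocked at $\alpha$. Give $x$ to $\beta$ and $y$ to $\alpha$. This preserves (G1), because an edge at $\alpha$ and an edge at $\beta$ could get the same image only if $\beta$ had a neighbour labelled $y$. Repeating these steps gives a complete proper labelling.

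\paragraph{Prescribed labels.} Let $\phi$ be a uniformly random complete proper labelling. Condition on the labels of $i$ free vertices, and let $\alpha$ be another free vertex. Suppose that $\phi(\alpha)=x$. By the same argument, we can swap the labels of $\alpha$ and $\beta$ for at least $M'-i$ unconditioned vertices $\beta$, where $M'=(1-O(n^{-1/5}))M$ is an integer. Each labelling results from at most $Dd$ such swaps. So the conditional probability that $\phi(\alpha)=x$ is at most $Dd/(M'-i)$.

For $j\leq M'$, it follows that $j$ prescribed labels occur with probability at most $(\mathrm eDd/M')^j=O(1/n)^j$. For $j>M'$, ignore $j-M'$ of the vertices; this costs $n^{M-M'}=O(1)^j$.

\paragraph{Wedges.} Fix $x\neq y$. A wedge $\alpha\alpha',\beta'\beta$ of $\phi$ that is not a wedge of $\phi_0$ is of one of two kinds. In each kind it prescribes the labels of some free vertices, and we give it weight $O(1/n)$ for each of them. By (G2), the edges with an end that is to be labelled $y$ have total weight $O(d)$, and the same holds for $x$.

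In the first kind, $\alpha'\neq\beta'$ have a common label $z$, and one of the edges, say $\alpha\alpha'$, has a free end. For given $z$, the choices of this edge have total weight $O(d/n)$. The choices of $z$ and $\beta'\beta$ have total weight $O(d)$.

In the second kind, $\alpha'=\beta'$ and, say, $\alpha$ is free. Here we prescribe only the labels of $\alpha$ and $\beta$. Given $\beta'\beta$, there are $O(d)$ choices for $\alpha$, each of weight $O(1/n)$.

The total weight of both kinds is thus $w=O(d^2/n)$. In a proper labelling each free vertex lies in $O(1)$ $xy$-wedges, since the middle label determines such a wedge up to $O(1)$ choices. So, for a large constant $C$, any $Cj$ of these wedges include $j$ whose prescribed free vertices are disjoint. This has probability at most $w^j/j!$, which is $n^{-\omega(1)}$ for a suitable $j=O(d^2/n)$, as $d^2/n\geq n^\varepsilon$.

Hence (G3) holds wvhp with a larger constant. Conditioning on it at most doubles all probabilities.\qed

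\end{document}
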